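\documentclass[12pt,a4paper]{amsart}
\usepackage[top=1.15in, bottom=1.15in, left=1.17in, right=1.17in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}

\title{Undeformable nilpotency via dimension expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract} Using general representations of a Kronecker quiver as structure constants, we construct irreducible components of the variety of Lie algebras which consist of nilpotent algebras. This disproves the Grunewald--O'Halloran conjecture in all large dimensions.
\end{abstract}
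\maketitle
\parindent0pt
\parskip1ex

\section{Introduction}\label{introduction}

Let $F$ be an algebraically closed field of characteristic different from two. The Lie brackets on $F^n$ form an affine variety ${\rm Lie}_n\subset{\rm Hom}(\Lambda^2F^n,F^n)$, on which ${\rm GL}_n$ acts by change of basis. A Lie algebra is a {\it degeneration} of another one if it lies in the closure of its orbit. Grunewald and O'Halloran \cite{GO} conjectured in 1993 that every complex nilpotent Lie algebra of dimension at least two is a degeneration of a Lie algebra not isomorphic to it. This strengthens the conjecture, attributed to Vergne \cite{V}, that no such algebra has an open orbit.

The conjecture of Grunewald and O'Halloran is proved in \cite{HT2} for algebras with a non-zero semisimple derivation and for all algebras of dimension seven, and in \cite{HT1} for filiform algebras of dimension eight. To our knowledge, the general case has remained open. We show that it fails, and that nilpotency can persist under all deformations.

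\begin{theorem}\label{main} For every sufficiently large $n$, the variety ${\rm Lie}_n$ has an irreducible component all of whose points are nilpotent of class at most three. A general point of this component is not a degeneration of any Lie algebra which is not isomorphic to it.
\end{theorem}

The class cannot be lowered to two, since complex algebras of class two are graded and thus covered by \cite{HT2}.

Reineke \cite{R} obtains dimension expanders, non-constructively, as general representations of Kronecker quivers, by excluding subrepresentations with the numerical criterion of Schofield. We need this for a single dimension vector, but we use many such expanders at once, as the cubic structure constants of a graded Lie algebra. Expansion forces the relations of this algebra to have degree at most three, which allows us to determine its deformations of non-positive weight. A final change of the bracket obstructs all those which would destroy nilpotency.

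Detecting a component through its tangent vectors of negative weight is a method from the theory of commutative algebras, due to Iarrobino and Emsalem \cite{IE}, Shafarevich \cite{Sh} and Jelisiejew \cite{J}. It does not suffice for graded Lie algebras, because the grading derivation always produces non-nilpotent deformations. This is the reason for the final step.

Section \ref{recollections} collects what we need on deformations and on general representations. The graded algebra is constructed and analysed in Section \ref{graded}. We prove Theorem \ref{main} in Section \ref{application}, and state some open questions in Section \ref{further}.

\section{Recollections on deformations and general representations}\label{recollections}

Let $E$ be an $n$-dimensional vector space. For alternating bilinear maps $\mu,\gamma:E\times E\to E$ and $f\in{\rm End}(E)$, we put
\begin{align*}
\partial_\mu\gamma(p,q,r)&=\sum_{\rm cyclic}\big(\mu(p,\gamma(q,r))+\gamma(p,\mu(q,r))\big),\\
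\partial_\mu f(p,q)&=\mu(fp,q)+\mu(p,fq)-f\mu(p,q).
\end{align*}
Let $\mu$ be a Lie bracket. The {\it cocycles}, that is, the $\gamma$ with $\partial_\mu\gamma=0$, form the Zariski tangent space at $\mu$ of the scheme defined by the Jacobi identity. The {\it coboundaries} $\partial_\mu f$ form the image of the differential of the orbit map, see \cite{NR}.

\begin{lemma}\label{component} Let $\A=\mu+\A_0$ be an affine space of Lie brackets on $E$. If every cocycle of $\mu$ is the sum of a coboundary and an element of $\A_0$, then $\mu$ is a smooth point of ${\rm Lie}_n$, and the closure of ${\rm GL}(E)\cdot\A$ is the only irreducible component through $\mu$.
\end{lemma}

\begin{proof} The differential of the action map ${\rm GL}(E)\times\A\to{\rm Lie}_n$ at $(1,\mu)$ maps onto the space of cocycles. The closure of the image is thus an irreducible subvariety through $\mu$ whose dimension is at least that of the tangent space at $\mu$. Both claims follow.
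\end{proof}

We will compute with cocycles by means of a presentation. Let $\g$ be a Lie algebra generated by a subspace $V$, let $\f$ be the free Lie algebra on $V$, and let $\rr$ be the kernel of $\pi:\f\to\g$. A cocycle $\gamma$ defines the Lie bracket $[\,,]+\epsilon\gamma$ on $\g\otimes F[\epsilon]/(\epsilon^2)$. The inclusion of $V$ extends to a homomorphism from $\f$ to this Lie algebra, which is given on $\rr$ by $r\mapsto\epsilon\varphi_\gamma(r)$. The map $\varphi_\gamma:\rr\to\g$ depends linearly on $\gamma$ and satisfies
\begin{equation}\label{equivariant}
\varphi_\gamma[p,r]=[\pi p,\varphi_\gamma r]\qquad(p\in\f,\ r\in\rr).
\end{equation}
If $\varphi_\gamma=0$, the homomorphism factors through a map $p\mapsto p+\epsilon f(p)$ on $\g$, and then $\gamma$ is the coboundary of $-f$.

A representation of the Kronecker quiver $K(m)$ of dimension vector ${\bf d}=(d_1,d_2)$ consists of linear maps $f_1,\ldots,f_m:F^{d_1}\to F^{d_2}$. A subrepresentation is a pair of subspaces such that all $f_l$ map the first into the second. We write $\langle{\bf d},{\bf e}\rangle=d_1e_1+d_2e_2-md_1e_2$. The following result builds on \cite{S,CB}.

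\begin{theorem}[{\cite[Section 2 and Proposition 3.4]{R}}]\label{reineke} Let $m\geq2$, $\langle{\bf d},{\bf d}\rangle\leq0$ and ${\bf e}\leq{\bf d}$. The representations of dimension vector ${\bf d}$ having a subrepresentation of dimension vector ${\bf e}$ form a Zariski-closed set, which is a proper subset if and only if $\langle{\bf e},{\bf d}-{\bf e}\rangle<0$.
\end{theorem}

Let $U=F^4$, and let $G\subset{\rm GL}(U)$ be the group of signed permutation matrices. Only scalars commute with $G$. For a trilinear form $\theta$ on $U$, we put
$$N_\theta=\{w\in U\otimes U:\theta(u,w)=0\mbox{ for all }u\in U\}.$$

\begin{lemma}\label{forms} There is a finite set $\G$ of trilinear forms on $U$, stable under permutations of the arguments and under the action of $G$ on each argument, such that:
\begin{enumerate}
\item For $\theta\in\G$ and $0\neq u\in U$, the bilinear form $\theta(u,\cdot,\cdot)$ has rank at least three. In particular, $\theta$ does not vanish on a product of three hyperplanes.
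\item An endomorphism of $U\otimes U$ preserving $N_\theta$ for all $\theta\in\G$ is a scalar.
\item The intersection of the $N_\theta$ for $\theta\in\G$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof} A trilinear form is the same as a representation of $K(4)$ by four maps $U\to U^*$. The rank condition says that these maps expand every line to dimension at least three, that is, that there is no subrepresentation of dimension vector $(1,2)$. Since $\langle(1,2),(3,2)\rangle=-1$, Theorem \ref{reineke} shows that this holds on a dense open set. So the forms satisfying the rank condition in each of the three arguments form a dense open set $\Omega$. The second statement in (1) follows, because a bilinear form vanishing on a product of two hyperplanes has rank at most two.

The $N_\theta$ for $\theta\in\Omega$ are dense in the Grassmannian of $12$-dimensional subspaces of $U\otimes U$. Invariance under a given endomorphism is a closed condition. An endomorphism preserving all these $N_\theta$ thus preserves all $12$-dimensional subspaces, hence all lines, and is a scalar. Each $\theta$ imposes linear conditions on the endomorphism, so finitely many $\theta$ suffice. We let $\G$ consist of these and their translates under the required symmetries. Finally, (2) implies (3), since a map of rank one with image in the intersection would preserve all $N_\theta$.
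\end{proof}

\section{A graded Lie algebra with expanders as structure constants}\label{graded}

Let $Q=I\sqcup J$ be a finite set. We call its elements {\it vertices}, and $I$ and $J$ its {\it blocks}. We fix a copy $U_a$ of $U$ for each vertex $a$. A {\it triple} is a three-element subset of $Q$ meeting both blocks. A {\it labelling} attaches to each triple $T$ an element $\lambda_T\in\G\cup\{0\}$, viewed as a trilinear form on $\prod_{a\in T}U_a$. We call $T$ {\it marked} if $\lambda_T\neq0$.

\begin{definition} A labelling has the extension property if the following holds for every set $S$ of at most five vertices and for each of the two blocks: any prescription of the labels of the triples $\{a,b,t\}$ with $a,b\in S$ is realized by some vertex $t\notin S$ of that block.
\end{definition}

Such labellings are provided by the usual argument for random structures, as in \cite{F}.

\begin{lemma}\label{random} For every sufficiently large $n$, there are blocks $I,J$ with at least ten elements each, and a labelling with the extension property which has exactly $n-4|Q|-16|I||J|$ marked triples.
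\end{lemma}

\begin{proof} Let $|I|=|J|=2N$, and let $Q'\subset Q$ contain $N$ vertices of each block. Label the $7N^3-3N^2$ triples meeting $Q'$ independently and uniformly at random. For given $S$, block and prescription, the vertices $t\in Q'\setminus S$ of that block realize the prescription independently, each with probability at least $(|\G|+1)^{-10}$. There are only polynomially many such data. So, with probability tending to one, each prescription is realized by a vertex of $Q'$. By Chebyshev's inequality, we may also assume that the number of marked triples meeting $Q'$ is $7\kappa N^3+O(N^2)$, where $\kappa=|\G|/(|\G|+1)$.

The other $N^2(N-1)$ triples can now be labelled arbitrarily. This realizes all $n$ in an interval of length $N^2(N-1)$ starting at $7\kappa N^3+O(N^2)$. For large $N$, consecutive intervals overlap.
\end{proof}

We fix such a labelling and put
$$X=\bigoplus_{i\in I}U_i,\quad Y=\bigoplus_{j\in J}U_j,\quad V=X\oplus Y,\quad W=X\otimes Y,\quad Z=\bigoplus_{T\ {\rm marked}}Fz_T.$$
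We write $W_{ij}=U_i\otimes U_j$. The space $E=V\oplus W\oplus Z$ has dimension $n$.

Let $\A$ be the set of all alternating brackets on $E$ with the following properties:
\begin{itemize}
\item $[x,y]=x\otimes y$ for $x\in X$, $y\in Y$;
\item $[X,X]$, $[Y,Y]$ and $[V,W]$ lie in $Z$, and $[W,W]=[Z,E]=0$;
\item $[x,[x',y]]=[x',[x,y]]$ and $[y,[y',x]]=[y',[y,x]]$ for $x,x'\in X$, $y,y'\in Y$.
\end{itemize}
This is an affine space, and we denote its space of directions by $\A_0$. The last condition is the only non-trivial case of the Jacobi identity. So $\A$ consists of nilpotent Lie brackets of class at most three.

We define $\mu_0\in\A$ by $[X,X]=[Y,Y]=0$ and
$$[v,[v',v'']]=\lambda_T(v,v',v'')z_T\qquad(v\in U_a,\ v'\in U_{a'},\ v''\in U_{a''}),$$
where $a,a'$ lie in one block, $a''$ lies in the other, and $T=\{a,a',a''\}$. The right hand side is zero unless $T$ is a marked triple. Let $\g=(E,\mu_0)$. The construction is symmetric in the two blocks.

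The algebra $\g$ is generated by $V$. It is graded by $\mathbb{Z}^Q$, with $U_a$ in degree $e_a$. We say that a degree {\it involves} a vertex if the corresponding coordinate is non-zero. The total degrees of $V$, $W$, $Z$ are $1$, $2$, $3$, and the total degree of a homogeneous map is called its {\it weight}. The algebra $\f$ and the ideal $\rr$ are graded in the same way, and a numerical subscript denotes the total degree. We have $\rr_2=\Lambda^2X\oplus\Lambda^2Y$ and $\rr_m=\f_m$ for $m\geq4$. A homogeneous element of $\f_3$ lies in $\rr_3$ unless its degree is that of some $z_T$. We identify $W_{ij}$ with the component of $\f$ of degree $e_i+e_j$.

The extension property will mostly be used as follows. Fix a block, a set $S$ of at most five vertices containing $i\in I$ and $j\in J$, and labels for the triples $\{a,b,t\}$ with $a,b\in S$ other than $\{i,j,t\}$. We call $t\notin S$ a {\it test vertex} for $W_{ij}$ if it lies in this block, realizes these labels, and $\{i,j,t\}$ is marked. Every form in $\G$ occurs as $\lambda_{\{i,j,t\}}$ for a test vertex. Thus Lemma \ref{forms} gives:
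\begin{itemize}
\item[(T1)] An element of $W_{ij}$ commuting with $U_t$ for all test vertices $t$ is zero.
\item[(T2)] An endomorphism of $W_{ij}$ preserving the centralizer of $U_t$ in $W_{ij}$ for all test vertices $t$ is a scalar.
\end{itemize}

The next lemma is the place where expansion is needed.

\begin{lemma}\label{generation} The ideal $\rr$ is generated by $\rr_2$ and $\rr_3$.
\end{lemma}

\begin{proof} It suffices to show $\f_4=[V,\rr_3]$. A linear form on $\f_4$ vanishing on $[V,\rr_3]$ is given by $[v,p]\mapsto\sigma(v,\pi p)$ for a bilinear form $\sigma$ on $V\times Z$. By symmetry, it is enough to prove $\sigma(U_a,z_T)=0$ for all vertices $a$ and all marked $T=\{i,i',j\}$ with $i,i'\in I$. We let $x\in U_i$, $x'\in U_{i'}$, $y\in U_j$ and $v\in U_a$.

Let $a\in I$. Since $[[v,x],[x',y]]\in[\rr_2,\f_2]\subset[V,\rr_3]$, we have
$$\sigma(v,[x,[x',y]])=\sigma(x,[v,[x',y]]).$$
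Let $a\in J$. Expanding $[[x,v],[x',y]]+[[x',y],[x,v]]=0$ gives
$$\sigma(v,[x,[x',y]])=\sigma(x,[v,[x',y]])+\sigma(x',[y,[x,v]])-\sigma(y,[x',[x,v]]).$$
In both cases, the left hand side is $\sigma(v,z_T)\lambda_T(x,x',y)$. In each term on the right, the second argument of $\sigma$ is a multiple of a fixed basis vector of $Z$. So the right hand side vanishes when $x$, $x'$ and $y$ lie in three suitable hyperplanes. By Lemma \ref{forms}(1), we get $\sigma(v,z_T)=0$.
\end{proof}

The homogeneous components of a cocycle of $\g$ are cocycles. If $\gamma$ has degree $\delta\in\mathbb{Z}^Q$, then so has $\varphi_\gamma$. By Lemma \ref{generation} and (\ref{equivariant}), $\gamma$ is a coboundary as soon as $\varphi_\gamma$ vanishes on $\rr_2$ and $\rr_3$. We will repeatedly use that, for $p\in\f_3$ of degree $\alpha$ and any $q\in\f$, the element $[p,q]$ is a linear combination of elements
\begin{equation}\label{expand}
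[v_1,[v_2,[v_3,q]]],
\end{equation}
where the $v_l$ are homogeneous generators whose degrees add up to $\alpha$.

\begin{lemma}\label{minustwo} Every cocycle of $\g$ of weight at most $-2$ is a coboundary.
\end{lemma}

\begin{proof} Let the cocycle have degree $\delta$, and let $\varphi$ be its associated map. For reasons of degree, we only have to show $\varphi(\rr_3)=0$ in the case of weight $-2$. Suppose that $p\in\rr_3$ is homogeneous with $0\neq\varphi(p)\in U_s$. Let $S$ consist of $s$ and the vertices involved in the degree of $p$. It contains all vertices involved in $\delta$.

Choose $t\notin S$ in the block not containing $s$, such that $t$ forms no marked triple with two vertices of $S$. For $0\neq v\in U_t$, we have $\varphi[v,p]=[v,\varphi p]\neq0$. By (\ref{expand}), some $p'=[v_2,[v_3,v]]\in\rr_3$ with $v_2\in U_a$, $v_3\in U_{a'}$ and $a,a'\in S$ has $\varphi(p')\neq0$. The degree of $\varphi(p')$ involves $t$. Thus $\varphi(p')\in U_t$ and $\delta=-e_a-e_{a'}$.

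Choose $i\in I$ and $j\in J$ different from $a,a',t$, such that $\{t,i,j\}$ is marked while $\{a,i,j\}$ and $\{a',i,j\}$ are not. For $w\in W_{ij}$, the element $[p',w]$ is a combination of elements $[u_1,[u_2,[u_3,w]]]$, where $(u_1,u_2,u_3)$ is a permutation of $(v_2,v_3,v)$. If $u_3\neq v$, then $[u_3,w]\in\rr_3$. Its image under $\varphi$ lies in $V$ and has a degree involving $i$ and $j$, so it is zero. If $u_3=v$, the image of $[u_2,[v,w]]\in\rr_4$ lies in $W$ and has a degree involving $t$, $i$ and $j$, so it is zero as well. Therefore $[\varphi p',W_{ij}]=0$, contradicting Lemma \ref{forms}(1).
\end{proof}

In weight $-1$, there are non-trivial cocycles. An element $h\in F^Q$ acts as a derivation of $\g$, multiplying the component of degree $\alpha$ by $\sum_ah_a\alpha_a$. Given a linear map $d:V\to F^Q$, we extend it by zero on $W\oplus Z$ and put
$$\gamma_d(p,q)=d(p)\cdot q-d(q)\cdot p.$$
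This is a cocycle, since $d$ vanishes on $[\g,\g]$ and its values are derivations.

\begin{lemma}\label{minusone} Every cocycle of $\g$ of weight $-1$ is the sum of a coboundary and some $\gamma_d$.
\end{lemma}

\begin{proof} Let the cocycle have degree $\delta$, and let $\varphi$ be its associated map.

First suppose that $\delta$ has a positive coordinate, say $\delta_b>0$ with $b\in J$. Let $p\in\rr_3$ have degree $\alpha$. If $\varphi(p)\neq0$, then $\varphi(p)\in W_{ab}$ for some $a\in I$, and $\alpha$ does not involve $b$. Let $S$ consist of $a$, $b$ and the vertices involved in $\alpha$. Take a test vertex $t\in J$ for $W_{ab}$ forming no other marked triple with two vertices of $S$, and let $v\in U_t$. By (\ref{expand}), $[v,p]$ is a combination of elements $[v_1,p']$ with $p'=[v_2,[v_3,v]]\in\rr_3$. The degree of $\varphi(p')\in W$ involves the two vertices $b,t\in J$, so $\varphi(p')=0$. Hence $[v,\varphi p]=0$, and (T1) gives $\varphi(p)=0$. Thus $\varphi(\rr_3)=0$. For $r\in\rr_2$, it follows that $[V,\varphi r]=0$, so $\varphi(r)=0$ too.

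In the remaining case, $\delta=-e_k$ for a vertex $k$, and we may assume $k\in I$. Then $\varphi$ vanishes in all degrees not involving $k$. We call $(a,b)\in(I\setminus\{k\})\times J$ a {\it free pair} if $\{k,a,b\}$ is not marked. We proceed in three steps.

{\it Step 1.} Fix $x\in U_k$. For $t\in I\setminus\{k\}$ and free pairs $(a,b)$, define
$$A_t:U_t\to U_t,\ v\mapsto\varphi[x,v],\qquad B_{ab}:W_{ab}\to W_{ab},\ w\mapsto\varphi[x,w].$$
Let $T=\{a,t,b\}$ be marked, with $(a,b)$ free and $t\in I\setminus\{k\}$. For $q\in\f$ of the degree of $z_T$, the element $\varphi[x,q]$ lies in $Fz_T$, and it vanishes if $q\in\rr_3$. Thus $\varphi[x,q]=\sigma_T\pi(q)$ for a scalar $\sigma_T$. Applying $\varphi$ to the Jacobi identity for $x,v,w$ yields
\begin{equation}\label{derivation}
\sigma_T[v,w]=[A_tv,w]+[v,B_{ab}w]\qquad(v\in U_t,\ w\in W_{ab}).
\end{equation}
So $B_{ab}$ preserves the centralizer of $U_t$, and by (T2) it is a scalar $\beta_{ab}$. By (\ref{derivation}) and Lemma \ref{forms}(1), $A_t$ is the scalar $h_t=\sigma_T-\beta_{ab}$. By the extension property, every $t\in I\setminus\{k\}$ occurs in such a triple $T$.

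If $(t,b)$ is also free, we obtain $h_t+\beta_{ab}=\sigma_T=h_a+\beta_{tb}$. For any two free pairs $(a,b)$ and $(a',b)$, there is a free pair $(t,b)$ such that $\{a,t,b\}$ and $\{a',t,b\}$ are marked. Hence $h_b=\beta_{ab}-h_a$ depends only on $b$. We put $h_k=0$. The vector $h=d(x)$ is linear in $x\in U_k$, and we let $d$ vanish on the other $U_a$. The operators attached to $\gamma_d$ are $A_t=h_t$ and $B_{ab}=h_a+h_b$. After subtracting $\gamma_d$, we may thus assume that all $A_t$ and $B_{ab}$ vanish, for all $x\in U_k$.

{\it Step 2.} Let $p\in\rr_3$ have degree $e_k+e_a+e_b$, with $a\in I\setminus\{k\}$ and $b\in J$. We claim $\varphi(p)=0$. The elements $[[x,x'],y]$ with $x\in U_k$, $x'\in U_a$, $y\in U_b$ lie in $\rr_3$ and are killed by $\varphi$. So we may assume that $p$ is a sum of elements $[x',[x,y]]$. Take a test vertex $t\in I\setminus\{k\}$ for $W_{ab}$ such that $(t,b)$ is free, and let $v\in U_t$. Then
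$$[v,[x',[x,y]]]=[x',[x,[v,y]]]+[x',[[v,x],y]]+[[v,x'],[x,y]].$$
The three terms on the right are killed by $\varphi$, because $B_{tb}=0$, $A_t=0$ and $\varphi[v,x']=0$, respectively. Hence $[v,\varphi p]=0$, and the claim follows from (T1).

{\it Step 3.} For $x\in U_k$ and $b\in J$, consider the endomorphism $w\mapsto\varphi[x,w]$ of $W_{kb}$. Let $t\in I$ be a test vertex for $W_{kb}$, and let $w$ commute with $U_t$ in $\g$. For $v\in U_t$, we have $[v,w]\in\rr_3$, and $\varphi[v,w]=0$ by Step 2. Therefore
$$[v,\varphi[x,w]]=[x,\varphi[v,w]]+[\varphi[v,x],w]=0.$$
By (T2), the endomorphism is a scalar $s_b(x)$. Applying $\varphi$ to the Jacobi identity for $x,x'\in U_k$ and $y\in U_b$ gives $\varphi[x,x']=s_b(x)x'-s_b(x')x$. So $s=s_b$ is independent of $b$.

Now let $d(x)=s(x)e_k$ on $U_k$, and $d=0$ on the other $U_a$. The map associated with $\gamma_d$ agrees with $\varphi$ on $[U_k,U_k]$ and on all $[U_k,W_{kb}]$, and it vanishes in all degrees whose $k$-th coordinate is at most one. After subtracting $\gamma_d$, the map $\varphi$ therefore vanishes on $\rr_2$, and on $\rr_3$ in all degrees $e_k+e_a+e_b$ with $a\in I$ and $b\in J$. It maps the other components of $\rr_3$ to degrees not occurring in $W$. This completes the proof.
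\end{proof}

\begin{lemma}\label{zero} Every cocycle of $\g$ of weight $0$ is the sum of a coboundary and an element of $\A_0$.
\end{lemma}

\begin{proof} Let $\gamma$ have degree $\delta$ and weight $0$. Its only components are $V\times V\to W$ and $V\times W\to Z$. We first remove its restriction to $X\times X$, which satisfies
\begin{equation}\label{koszul}
[x,\gamma(x',x'')]+[x',\gamma(x'',x)]+[x'',\gamma(x,x')]=0\qquad(x,x',x''\in X).
\end{equation}
Suppose that $0\neq\gamma(U_i,U_{i'})\subset W_{ab}$ with $i,i'\in I$. Take a test vertex $t\in I\setminus\{i,i'\}$ for $W_{ab}$. The non-zero values of $\gamma$ on $U_t\times X$ have degrees involving $t$ and $b$, so they can only exist if $\delta=e_b-e_k$ for some $k\in I$. If $\delta$ is not of this form, (\ref{koszul}) gives $[U_t,\gamma(U_i,U_{i'})]=0$, contradicting (T1).

So let $\delta=e_b-e_k$. Fix $x''\in U_k$, and define $\psi_a:U_a\to W_{ab}$ by $\psi_a(x)=\gamma(x,x'')$ for $a\in I\setminus\{k\}$. For $a,t\in I\setminus\{k\}$, equation (\ref{koszul}) reads
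\begin{equation}\label{twin}
[x,\psi_tv]=[v,\psi_ax]\qquad(x\in U_a,\ v\in U_t).
\end{equation}
Let $a\neq a'$ in $I\setminus\{k\}$, let $g\in G$ and $\theta\in\G$, and identify all $U_c$ with $U$. Choose $t\in I\setminus\{a,a',k\}$ such that
$$\lambda_{\{t,a,b\}}(v,x,y)=\theta(v,x,y),\qquad\lambda_{\{t,a',b\}}(v,x,y)=\theta(v,g^{-1}x,y).$$
The left hand side of (\ref{twin}) has the same coefficient for $x\in U_a$ as for $gx\in U_{a'}$. Comparing the right hand sides gives
$$\psi_ax-(g^{-1}\otimes1)\psi_{a'}(gx)\in N_\theta.$$
As $\theta$ is arbitrary, this difference vanishes by Lemma \ref{forms}(3). Taking $g=1$ shows that all $\psi_a$ coincide, and then they commute with $G$. Hence $\psi_a(x)=x\otimes f(x'')$ for a linear map $f:U_k\to U_b$.

After subtracting the coboundary of $f$, extended by zero, we have $\gamma(U_a,U_k)=0$ for all $a\in I\setminus\{k\}$. Now (\ref{koszul}) shows that $\gamma(U_k,U_k)\subset W_{kb}$ commutes with $U_t$ for all $t\in I\setminus\{k\}$, so it is zero by (T1). Thus $\gamma$ vanishes on $X\times X$.

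In the same way, we make $\gamma$ vanish on $Y\times Y$. Subtracting the coboundary of an endomorphism of $W$, we make it vanish on $X\times Y$. Neither step affects the earlier ones. The cocycle equation now states that $\gamma(x,[x',y])$ is symmetric in $x,x'$, and that $\gamma(y,[y',x])$ is symmetric in $y,y'$. So $\gamma\in\A_0$.
\end{proof}

\section{Application to degenerations}\label{application}

We now change the bracket so that the cocycles $\gamma_d$ become obstructed. Let $\omega$ be an alternating form on $V$ which is non-degenerate on each $U_a$, and for which distinct $U_a$ are orthogonal. Define
$$\eta(v,v')=\omega(v,v')\sum_{T\ {\rm marked}}z_T\qquad(v,v'\in V),$$
and let $\eta$ vanish if one argument lies in $W\oplus Z$. Then $\eta\in\A_0$ has weight $1$, and
$$\mu=\mu_0+\eta\in\A.$$

\begin{lemma}\label{obstruction} If $\partial_{\mu_0}\gamma_0+\partial_\eta\gamma_d=0$ for an alternating map $\gamma_0$ of weight $0$, then $d=0$.
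\end{lemma}

\begin{proof} We evaluate the equation on $x\in U_a$, $x'\in U_{a'}$, $x''\in U_{a''}$ with $a,a',a''\in I$. We take the coefficient of $z_T$ for a marked triple $T$ containing none of $a,a',a''$. Since $X$ is abelian in $\g$, the first summand is $\sum_{\rm cyclic}[x,\gamma_0(x',x'')]$, which does not contribute to this coefficient. Writing $h_T=\sum_{c\in T}h_c$ for $h\in F^Q$, we obtain
\begin{equation}\label{weights}
\sum_{\rm cyclic}\big(d(x)_T-d(x)_{a'}-d(x)_{a''}\big)\,\omega(x',x'')=0.
\end{equation}
Fix $k\in I$ and $x\in U_k$, and put $h=d(x)$. For $i\in I\setminus\{k\}$, choose $x',x''\in U_i$ with $\omega(x',x'')\neq0$. Then (\ref{weights}) gives
$$h_T=2h_i\qquad\mbox{for all marked $T$ with }k,i\notin T.$$
By the extension property, any three vertices of $I$ are avoided by some marked triple. So $h_i$ has the same value $\rho$ for all $i\in I\setminus\{k\}$, and $h_T=2\rho$ for all marked $T$ not containing $k$. Every $j\in J$ lies in such a triple together with two vertices of $I$, which gives $h_j=0$. There is also such a triple with two vertices in $J$, which gives $\rho=2\rho$. Hence $d(x)=s(x)e_k$ for a linear form $s$ on $U_k$.

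Finally, take $x,x',x''\in U_k$ in (\ref{weights}). This gives $2s\wedge\omega=0$ on $U_k$. Since $\omega$ is non-degenerate on this four-dimensional space, $s=0$. Thus $d$ vanishes on $X$, and by symmetry on $Y$.
\end{proof}

\begin{proposition}\label{tangent} Every cocycle of $\mu$ is the sum of a coboundary and an element of $\A_0$.
\end{proposition}

\begin{proof} The elements of $\A_0$ are cocycles of $\mu$, because $\A$ is an affine space of Lie brackets. We have $\partial_\mu=\partial_{\mu_0}+\partial_\eta$, where the first summand preserves weights and the second raises them by one. Write a cocycle of $\mu$ as a sum of components $\gamma_m$ of weight $m$. Its lowest component is a cocycle of $\g$. Subtracting $\partial_\mu f$, for $f$ of weight $m$, subtracts $\partial_{\mu_0}f$ from $\gamma_m$ and does not change the lower components.

By Lemmas \ref{minustwo} and \ref{minusone}, we may therefore assume that $\gamma_m=0$ for $m\leq-2$, and that $\gamma_{-1}=\gamma_d$ for some linear map $d:V\to F^Q$. The cocycle equation in weight $0$ is then the equation of Lemma \ref{obstruction}, so $d=0$. Now $\gamma_0$ is a cocycle of $\g$, and Lemma \ref{zero} allows us to remove it.

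What remains has positive weight, so it is a map $V\times V\to Z$. Subtracting the coboundary of a map $W\to Z$, we can make it vanish on $X\times Y$. It then belongs to $\A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] By Lemma \ref{random}, our construction is available for all sufficiently large $n$. By Proposition \ref{tangent} and Lemma \ref{component}, the closure $\mathcal{C}$ of ${\rm GL}(E)\cdot\A$ is an irreducible component of ${\rm Lie}_n$. Being nilpotent of class at most three is a closed condition, so it holds on all of $\mathcal{C}$.

Consider the points $\nu\in\mathcal{C}$ which lie on no other component, and whose orbits have the maximal dimension occurring in $\mathcal{C}$. They form a dense open subset of $\mathcal{C}$. Let such a $\nu$ be a degeneration of $\nu'$. The orbit closure of $\nu'$ is irreducible and contains $\nu$, so it lies in $\mathcal{C}$. If $\nu$ and $\nu'$ were not isomorphic, the orbit of $\nu'$ would have larger dimension than that of $\nu$, which is impossible.
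\end{proof}

For $F=\mathbb{C}$, we have shown in particular that every Lie bracket sufficiently close to $\mu$ is nilpotent.

\section{Further directions}\label{further}

Theorem \ref{main} does not decide the conjecture of Vergne. A counterexample to that conjecture would require a component consisting of nilpotent algebras which, in addition, has a dense orbit. Our construction offers no way to remove the parameters in the bracket $V\times W\to Z$.

The dimensions provided by Lemma \ref{random} are very large, whereas \cite{HT2} excludes complex counterexamples of dimension seven.

\begin{question} What is the smallest $n\geq2$ for which ${\rm Lie}_n$ has a component consisting of nilpotent algebras?
\end{question}

The space $\A$ depends only on the dimensions of $X$, $Y$ and $Z$. The labelling served only to find one point of $\A$ at which the tangent space can be computed. In view of the numerical criterion of Theorem \ref{reineke}, one may hope for a sharp answer to the following question.

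\begin{question} For which values of $\dim X$, $\dim Y$ and $\dim Z$ is the closure of ${\rm GL}(E)\cdot\A$ an irreducible component of ${\rm Lie}_n$?
\end{question}

\end{document}
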